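\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\OO}{{\mathcal O}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\UU}{{\mathcal U}}
\newcommand{\VV}{{\mathcal V}}
\newcommand{\QQ}{{\mathcal Q}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\De}{\Delta}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\id}{\operatorname{id}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{rems}{Remarks}

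\title[A genus gap on very general Jacobians]
{A superlinear gap for the genus of curves on a very general Jacobian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that on the Jacobian of a very general complex curve $C$ of genus $g$
every curve of geometric genus at most $g^{3/2}/600$ is a translate of a
multiple of the Abel--Jacobi curve. The gap established by Marcucci, in answer
to a conjecture of Naranjo and Pirola, was linear in $g$. For curves lying in
small symmetric powers of $C$ we obtain a quadratic bound, which is of the
optimal order.
\end{abstract}

\maketitle

\centerline{\sc Introduction}

\medskip

Fix a very general smooth projective complex curve $C$ of genus $g\ge 4$, and
let $\iota:C\to J$ be an Abel--Jacobi embedding into its Jacobian. Since $J$ is
simple, every curve on $J$ has geometric genus $h\ge g$. Equality holds for the
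translates of the curves $[m]\iota(C)$, where $[m]$ is the multiplication by a
nonzero integer. Bardelli and Pirola showed in \cite{BP} that every curve of
genus $g$ on $J$ is birational to $C$. Naranjo and Pirola conjectured in
\cite{NP} that there are no curves with $g<h<2g-2$, and this was proved by
Marcucci in \cite{Mar}; for small $g$ she also excluded $h=2g-2$. As far as we
know, no larger gap has been established. Note that at $h=2g-1$ the double
covers of $C$ appear, so to go further one has to classify morphisms to $J$
rather than exclude them. The problem is to decide whether the gap really ends
near $2g$, or at least at a linear function of $g$. We show that it does not.

\begin{thm}\label{mainthm}
Let $D$ be a smooth connected projective curve of genus
$$h\le \frac{g^{3/2}}{600},$$
and let $f:D\to J$ be a nonconstant morphism. Then there is a unique
nonconstant morphism $\pi:D\to C$, and $f$ is a translate of
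$[m]\circ\iota\circ\pi$ for some $m\in\Z$.
\end{thm}

Here are two consequences.

\begin{cor}\label{gapcor}
Every irreducible curve on $J$ of geometric genus $h\le g^{3/2}/600$ is a
translate of $[m]\iota(C)$ for some $m\neq 0$. In particular, there are no
curves on $J$ with $g<h\le g^{3/2}/600$.
\end{cor}

\begin{cor}\label{factorcor}
Let $D$ be a smooth connected projective curve of genus at most $g^{3/2}/600$.
Then $J$ is an isogeny factor of the Jacobian of $D$ if and only if $D$ covers
$C$. In that case $J$ occurs with multiplicity one.
\end{cor}

For comparison, de Gaay Fortman and Schreieder proved in \cite{GS} that no
power $J^k$ with $k\ge 2$ is itself isogenous to a Jacobian. On a very general
abelian variety the genus of a curve is at least quadratic in the dimension by
a theorem of Pirola \cite{Pir}, but there one has $g(g+1)/2$ moduli to work
with and no exceptional curves to account for.

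One ingredient of the proof of Theorem \ref{mainthm} is a bound for curves in
the symmetric powers $C^{(n)}$. Let us call an irreducible curve in $C^{(n)}$
{\it essential} if its general point is a reduced divisor and no point of $C$
belongs to all the divisors that it parametrizes.

\begin{thm}\label{symthm}
Let $2\le n\le g/12$. Then the geometric genus $h$ of every essential curve in
$C^{(n)}$ satisfies
$$2h-2\ge \Bigl(\frac{g}{12}-n\Bigr)(g-2n+1).$$
\end{thm}

For example, every curve on the surface $C^{(2)}$, other than the diagonal and
the curves $x+C$, has genus at least $(1/24-o(1))g^2$.

To pass from Theorem \ref{symthm} to Theorem \ref{mainthm} we attach to a pair
of points $p,q\in D$ an integer $r(p,q)$. It is a rank of the infinitesimal
invariant of $f(p)-f(q)$ in the directions of Schiffer variations of $C$. If
this rank is small along a curve in $D\times D$, then the invariant is
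essentially the multiplication by a rational $1$-form on $C$. The poles of this
form move in a small symmetric power, so Theorem \ref{symthm} applies. If the
rank is generically large, then the minors give sections of a line bundle of
degree at most $2h-2$ on each factor of $D\times D$ that vanish to a high order
on the diagonal. This contradicts the Hodge index theorem.

Several of the tools are borrowed. The infinitesimal invariant and its
evaluation on Schiffer variations are due to Griffiths \cite{Gr}. The
determinants in Section \ref{symsec} are versions of the adjoint forms of
Collino and Pirola \cite{CP}. Bounding the genus by means of sections of the
normal bundle that come from deformations of the ambient variety goes back to
Clemens \cite{Cl}. The use of traces of holomorphic forms goes back to Mumford
\cite{Mum}; it was applied to the gonality of moving curves in $C^{(n)}$ by
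Bastianelli \cite{Bas}, and to self-correspondences of $C$ by Lazarsfeld and
Martin \cite{LM}.

\begin{rems}
1. We do not determine the exact size of the gap. The surface
$C^{(2)}\subset J$ contains an essential curve of genus $(5/8+o(1))g^2$ (see
\ref{examplesec}). Thus, Theorem \ref{symthm} has the right order for $n=2$,
while the optimal exponent in Theorem \ref{mainthm} lies between $3/2$ and $2$.
We expect it to be $2$.

\noindent
2. The constants are not optimized. Corollary \ref{gapcor} improves on
\cite{Mar} only for large $g$; for example, it does so for all $g\ge 1200^2$.
\end{rems}

\noindent
{\it Notation.} We set $V=H^0(C,K_C)$ and $\de=\lfloor (g+3)/2\rfloor$. For an
effective divisor $E$ on $C$ we write $V(-E)=H^0(C,K_C(-E))$. We identify
$H^1(J)$ with $H^1(C)$ using $\iota^*$. The letters $D$ and $Y$ always denote
smooth connected projective curves. For a morphism of curves $\pi$ we denote by
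$\pi_*$ the trace map on $1$-forms; it is zero if $\pi$ is constant. Values of
sections of line bundles at a point are taken in some fixed trivialization of
the fiber. Local constructions refer to the analytic topology.

\section{Very general curves: a short review}

By saying that $C$ is very general we mean that its moduli point lies on no
proper closed subset of $\MM_g$ defined over $\Q$. Then $\End(J)=\Z$ (see
\cite{Koi}). In particular, $J$ is simple, so the target of a morphism of
degree $\ge 2$ from $C$ to a smooth curve is $\PP^1$.

Also, $C$ satisfies the Brill--Noether theorem (see \cite{ACGH}, Ch.~V): the
variety $W^r_d$ is nonempty if and only if $g-(r+1)(g-d+r)\ge 0$, and for
$d\le g+r$ this number is then its dimension. We will use the following
consequences.

\begin{itemize}
\item[(BN1)] The gonality of $C$ is $\de$. Hence, an effective divisor of
degree $<\de$ imposes independent conditions on $V$.
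\item[(BN2)] One has $\dim W^1_{\de+1}\ge 2$.
\item[(BN3)] A divisor $E$ of degree $<2g/3+2$ has $h^0(E)\le 2$.
\end{itemize}

Note that a curve that covers $C$ also has gonality at least $\de$, since the
push-forward of a pencil is a nonconstant family of linearly equivalent
divisors of the same degree.

\begin{lem}\label{deflem}
Let $Y\to J$ or $Y\to C^{(n)}$ be a morphism. Then there is a linear map
$H^1(C,T_C)\to H^1(Y,T_Y):\xi\mapsto\xi_Y$ such that the morphism extends to
the first order deformations given by $\xi$ and $\xi_Y$.
\end{lem}

\begin{proof}
The curves and the morphism are defined over a finitely generated subfield of
$\C$. Hence, they form the fiber of a family over a smooth $\Q$-variety $S$ at
a complex point $s$ lying over the generic point. The map $S\to\MM_g$ is
dominant, so it is smooth at $s$. It remains to choose a linear section of the
surjection $T_sS\to H^1(C,T_C)$.
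\end{proof}

For a morphism $f:D\to J$ we denote by
$$f_*:H^0(D,K_D)\to V$$
the transpose of $f^*:H^1(C,\OO_C)\to H^1(D,\OO_D)$ under Serre duality. It is
additive in $f$, and $(\iota\circ\pi)_*=\pi_*$ for $\pi:D\to C$. If $f$ is
nonconstant, then $f^*$ is injective and $f_*$ is surjective, because $J$ is
simple.

\begin{lem}\label{philem}
For every $f:D\to J$ there is a linear map
$\phi:H^0(D,K_D^2)\to H^0(C,K_C^2)$ such that
$$\phi(f^*v\cdot\om)=v\cdot f_*\om$$
for all $v\in V$ and $\om\in H^0(D,K_D)$.
\end{lem}

\begin{proof}
Let $\phi$ be the transpose of the map $\xi\mapsto\xi_D$ of Lemma
\ref{deflem}. In the family constructed there, $f^*$ is a morphism of
variations of Hodge structure. Therefore, $\xi_D\cup f^*v=f^*(\xi\cup v)$ in
$H^1(D,\OO_D)$. Pairing with $\om$ we get the assertion.
\end{proof}

We also need two classical facts valid for all curves. First, a divisor class
$M$ on $D\times D$ acts on $H^0(D,K_D)$ as a correspondence. Let $\|M\|$ be
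the Hilbert--Schmidt norm of this operator with respect to the $L^2$-metric,
and let $d_1,d_2$ be the degrees of $M$ on the fibers of the two projections.
The K\"unneth decomposition gives $M^2=2d_1d_2-2\|M\|^2$. Hence,
\begin{equation}\label{hodgeeq}
\|M\|\le\sqrt{d_1d_2}\quad\text{if $M$ is nef.}
\end{equation}

Second, let $\mu=(\mu_\alpha)$ be a collection of meromorphic functions on the
members of an open covering of $Y$, such that the differences
$\mu_\alpha-\mu_\beta$ are holomorphic. Then for $\eta\in H^0(Y,K_Y)$ the sum
$\sum_{y}\Res_y(\mu\eta)$ is, up to a universal constant, the Serre pairing of
$\eta$ with the class of the cocycle $(\mu_\alpha-\mu_\beta)$. It vanishes for
all $\eta$ if and only if there is a rational function on $Y$ with the same
principal parts as $\mu$.

\section{Curves in symmetric powers}\label{symsec}

\subsection{}
Let $\si:Y\to C^{(n)}$ be the normalization of an essential curve, where
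$n\ge 2$. We denote by $\Ga_y$ the divisor $\si(y)$ and by
$\Ga\subset Y\times C$ the total space of this family. The curve $\Ga$ is
reduced and finite over both factors. Let $a$ be its degree over $C$. Thus,
every point of $C$ lies on at most $a$ of the divisors $\Ga_y$, and a general
point lies on exactly $a$ of them.

We are going to construct holomorphic $1$-forms on $Y$ whose zeros we can
control. Counting the zeros will bound the genus in terms of $a$, and taking
traces will bound $a$.

\begin{lem}\label{formlem}
There exist a reduced divisor $X$ of degree $n-1$ on $C$ and a nonempty
Zariski open subset $Y^0\subset Y$ with the following property. For every
$v_1,\ldots,v_n\in V(-X)$ there is a form $\Om\in H^0(Y,K_Y)$ such that, for
$y\in Y^0$, one has $\Om(y)\neq 0$ if and only if $v_1,\ldots,v_n$ restrict to
a basis of $H^0(K_C|_{\Ga_y})$.
\end{lem}

\begin{proof}
Let $x\in C$ and let $t$ be a coordinate on a disc $B$ centered at $x$.
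Consider the Schiffer variation at $x$, i.e., the first order deformation
obtained by gluing $B$ and $C\setminus x$ by means of the vector field
$t^{-1}\partial_t$. The induced deformation of $C^{(n)}$ is described as
follows. Locally on $C^{(n)}$ we can write the variable divisor as $E'+E''$,
where $E'$ lies in $B$, $E''$ lies in $C\setminus x$, and the supports are
disjoint. Such a decomposition trivializes the deformation. In the
corresponding chart consider the meromorphic vector field
$$\theta=\sum_i t_i^{-1}\partial_{t_i},$$
where $t_i$ are the coordinates of the points of $E'$. It is holomorphic
outside $x+C^{(n-1)}$. The differences of these fields on overlaps are
holomorphic and form, up to sign, the Kodaira--Spencer cocycle.

By Lemma \ref{deflem} the pull-back of this cocycle defines a class in the
image of $H^1(Y,T_Y)\to H^1(Y,\si^*T_{C^{(n)}})$. Hence, after refining the
covering, we can add holomorphic sections to the $\si^*\theta$ so as to obtain
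local meromorphic sections $s_x$ of $\si^*T_{C^{(n)}}$ that agree on overlaps
modulo $d\si(T_Y)$.

Choose a point $y_1\in Y$ such that $\Ga_{y_1}=x_1+\ldots+x_n$ is reduced and
each of the $n$ local maps $Y\to C$ defined by $\Ga$ is unramified at $y_1$.
Set $X=x_1+\ldots+x_{n-1}$ and
$$w=s_{x_1}\wedge\ldots\wedge s_{x_{n-1}}\wedge d\si.$$
This is a global meromorphic section of $K_Y\otimes\si^*\det T_{C^{(n)}}$.
Near $y_1$ we use the coordinates $t_1,\ldots,t_n$ on $C^{(n)}$, where $t_i$
is centered at $x_i$. Then $s_{x_i}-t_i^{-1}\partial_{t_i}$ is holomorphic, so
the value of $t_1\ldots t_{n-1}w$ at $y_1$ is
$\si^*dt_n\otimes\partial_{t_1}\wedge\ldots\wedge\partial_{t_n}$. Thus,
$w\neq 0$. Let $Y^0$ be the complement of its zeros and poles.

Every $v\in V$ induces a holomorphic $1$-form $\tilde v$ on $C^{(n)}$. Its
value at $E$ is the restriction of $v$ to $H^0(K_C|_E)=T^*_EC^{(n)}$. We set
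$$\Om=\langle \tilde v_1\wedge\ldots\wedge\tilde v_n,w\rangle.$$
This form has the required zeros on $Y^0$. Locally it is the determinant with
the entries $\tilde v_j(s_{x_i})$ and $\si^*\tilde v_j$. If $v=b(t)dt$ vanishes
at $x$, then $\tilde v(\theta)=\sum_i b(t_i)/t_i$ is holomorphic. Hence, all
the entries are holomorphic, and so is $\Om$.
\end{proof}

From now on we shrink $Y^0$ so that the divisors $\Ga_y$ with $y\in Y^0$ are
reduced, pairwise distinct, and disjoint from $X$.

\begin{lem}\label{pencillem}
There is a morphism $\psi:C\to\PP^1$ of degree $\de$ or $\de+1$ whose general
fiber has at most one point in common with each $\Ga_y$.
\end{lem}

\begin{proof}
Let $\Sigma\subset C\times C$ be the closure of the set of pairs of distinct
points lying on a common $\Ga_y$. It is enough to find $\psi$ such that the
curve $\{\psi(x)=\psi(x')\}$ contains no one-dimensional component of $\Sigma$.

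Suppose that one such component is contained in the curves associated with
$\psi$ and $\psi'$, both of degree $\le\de+1$. Then $(\psi,\psi')$ is not
birational onto its image, so $\psi$ and $\psi'$ factor through the same
morphism $C\to\PP^1$. Its degree is at least $\de$, and $\de+1<2\de$. Hence,
$\psi$ and $\psi'$ differ by an automorphism of $\PP^1$. Thus, only finitely
many pencils are excluded. On the other hand, if $C$ had only finitely many
base point free pencils of degree $\le\de+1$, then we would have
$\dim W^1_{\de+1}\le 1$, contrary to (BN2).
\end{proof}

\begin{prop}\label{degprop}
One has $a\ge g/12-n$.
\end{prop}

\begin{proof}
We can assume that $a<\de$. Let $A=b_1+\ldots+b_e$ be a general fiber of the
morphism $\psi$ of Lemma \ref{pencillem}. The sets
$$S_i=\{y\in Y: b_i\in\Ga_y\}$$
are pairwise disjoint and contained in $Y^0$, and $A$ is disjoint from $X$.
Fix $y_0\in S_1$.

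Given a holomorphic $1$-form on $Y$, we can pull it back to the normalization
of $\Ga$ and take the trace along $\Ga\to C\to\PP^1$. The result is zero.
Since all the maps involved are unramified over our general fiber, we conclude
that
\begin{equation}\label{traceeq}
\begin{array}{c}
\text{a holomorphic $1$-form on $Y$ that vanishes on}\\
\text{$(S_1\cup\ldots\cup S_e)\setminus y_0$ also vanishes at $y_0$.}
\end{array}
\end{equation}

The $e$ divisors $\Ga_{y_0}-b_1+b_i$ are distinct and have a common point,
because $n\ge 2$. Since $a<e$, one of them is not of the form $\Ga_y$. We may
assume that this happens for $i=2$. Then for every
$y\in (S_1\cup S_2)\setminus y_0$ there is a point $c_y\in\Ga_y$ that belongs
neither to $\Ga_{y_0}$ nor to $A$. Indeed, if $y\in S_i$, then $b_i$ is the
only point of $\Ga_y$ in $A$, and $\Ga_y-b_i\neq\Ga_{y_0}-b_1$ for $i=1,2$.

Let $E$ be the reduced divisor consisting of the points of $X$, the points of
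$\Ga_{y_0}-b_1$, and the points $c_y$. It is disjoint from $A$ and
$\deg E\le 2n+2a-3$. We claim that $h^0(A+E)\ge 3$. Otherwise
$H^0(A+E)=H^0(A)$ is two-dimensional, and every nonconstant function in it has
a pole at $b_2$. Then the reduced divisor $R=A+E-b_2$ has $h^0(R)=1$, so it
imposes independent conditions on $V$. Hence, we can find $v_1,\ldots,v_n$ in
$V(-(R-\Ga_{y_0}))\subset V(-X)$ that restrict to a basis of
$H^0(K_C|_{\Ga_{y_0}})$. All these forms vanish at $b_3,\ldots,b_e$ and at the
points $c_y$. Therefore, the form $\Om$ of Lemma \ref{formlem} vanishes on
$(S_1\cup\ldots\cup S_e)\setminus y_0$ but not at $y_0$. This contradicts
(\ref{traceeq}) and proves the claim.

Now (BN3) gives $e+2n+2a-3\ge 2g/3+2$. Since $e\le (g+5)/2$, we get
$2n+2a\ge g/6$.
\end{proof}

\subsection{Proof of Theorem \ref{symthm}}
Fix $y\in Y^0$. The divisor $X+\Ga_y$ has degree $2n-1<\de$, so it imposes
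independent conditions on $V$. Let $G$ be a general effective divisor of degree
$g-2n+1$. Then $V(-X-G)$ maps isomorphically onto $H^0(K_C|_{\Ga_y})$. Applying
Lemma \ref{formlem} to a basis of this space we get a nonzero form $\Om$ that
vanishes at all $y'\in Y^0$ such that $\Ga_{y'}$ meets $G$. Since $G$ is
general, there are $a(g-2n+1)$ such points. Hence,
$$2h-2\ge a(g-2n+1),$$
and the theorem follows from Proposition \ref{degprop}.
\qed

\medskip

We will use the theorem in the following form.

\begin{cor}\label{graphcor}
Let $Y$ be a curve of genus at most $g^2/53$. Let $\Ga\subset Y\times C$ be a
reduced curve, finite over both factors, of degree $n$ over $Y$, where
$1\le n\le g/24$. Then $\Ga$ is the graph of a morphism $Y\to C$. In
particular, if $g\ge 48$, there is at most one nonconstant morphism $Y\to C$.
\end{cor}

\begin{proof}
If $n\ge 2$, then the image of $Y$ in $C^{(n)}$ is an essential curve. By
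Theorem \ref{symthm} its genus exceeds
$\frac12\cdot\frac{g}{24}\cdot\frac{11g}{12}>g^2/53$, which is impossible.
\end{proof}

\section{The rank of the infinitesimal invariant}

\subsection{}
We begin with some linear algebra. Let $U\subset V$ be a subspace and let
$F:U\to H^0(C,K_C^2)$ be a linear map. Every point $x\in C$ gives two
functionals on $U$:
$$e_x(v)=v(x),\qquad F_x(v)=F(v)(x).$$
Let $r(F)$ be the largest $k\ge 0$ for which there exist $x_1,\ldots,x_k$ with
\begin{equation}\label{wedgeeq}
e_{x_1}\wedge F_{x_1}\wedge\ldots\wedge e_{x_k}\wedge F_{x_k}\neq 0
\quad\text{in }\textstyle\bigwedge^{2k}U^*.
\end{equation}
The left-hand side does not change if we add to $F$ the operator of
multiplication by an element of $V$.

\begin{lem}\label{ranklem}
Let $r=r(F)$ and assume that $2r<\dim U$.

\noindent
(i) Let $x_1,\ldots,x_r$ satisfy (\ref{wedgeeq}), and let $U'\subset U$ be the
common kernel of the $2r$ functionals $e_{x_i},F_{x_i}$. Then there is a
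rational $1$-form $\la$ on $C$ such that $F(v)=\la v$ for all $v\in U'$.

\noindent
(ii) For every $k$ and every $x_1,\ldots,x_k$ the span of the functionals
$e_{x_i},F_{x_i}$ has dimension at most $k+2r$.
\end{lem}

\begin{proof}
(i) By the maximality of $r$, the restrictions of $e_x$ and $F_x$ to $U'$ are
linearly dependent for every $x$. This means that $vF(v')=v'F(v)$ for all
$v,v'\in U'$.

\noindent
(ii) The condition is closed, so we may assume that no $x_i$ is a pole of
$\la$. Then the functionals $F_{x_i}-\la(x_i)e_{x_i}$ vanish on the subspace
$U'$ of codimension $2r$.
\end{proof}

\subsection{}\label{invsec}
Let $f:D\to J$ be a nonconstant morphism, where $D$ has genus $h$, and let
$\phi$ be as in Lemma \ref{philem}. Consider the evaluation map
$$V\otimes\OO_{D\times D}\to pr_1^*K_D\oplus pr_2^*K_D$$
defined by $f^*$. It has generic rank $2$, since $f^*$ is injective on $V$.
Let $\VV$ be its kernel and $\QQ$ its image. The sheaf $\QQ$ is torsion free,
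so it is locally free on the complement $P\subset D\times D$ of a finite set.
Over $P$ the sheaf $\VV$ is a subbundle of corank $2$. Let $\LL$ be the line
bundle on $D\times D$ extending $\bigwedge^2\QQ|_P$. It is globally generated
on $P$ and embeds into $K_D\boxtimes K_D$. Hence, $\LL$ is nef and its degrees
on the fibers of both projections are at most $2h-2$.

For $z=(p,q)$ let $\om_z$ be a differential of the third kind on $D$ with
simple poles at $p$ and $q$ and residues $1$ and $-1$; for $p=q$ it is a
holomorphic differential. Locally on $D\times D$ we can choose $\om_z$
depending holomorphically on $z$, by integrating a bidifferential of the
second kind from $q$ to $p$. If $f^*v$ vanishes at $p$ and $q$, then
$f^*v\cdot\om_z$ is a holomorphic quadratic differential. Thus, for $z\in P$ we
can define
$$F^z:\VV_z\to H^0(C,K_C^2),\qquad F^z(v)=\phi(f^*v\cdot\om_z).$$
These maps depend holomorphically on $z$. By Lemma \ref{philem},
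\begin{equation}\label{changeeq}
\begin{array}{c}
\text{adding $\om\in H^0(D,K_D)$ to $\om_z$ adds to $F^z$}\\
\text{the multiplication by $f_*\om$.}
\end{array}
\end{equation}
Therefore, the number $r(z)=r(F^z)$ is well defined, and it is zero on the
diagonal $\De$.

\begin{lem}\label{syslem}
Let $k\ge 1$ and suppose that $r(z)\ge k$ for some $z\in P$. Then there is a
nonempty linear system $\La_k\subset|\LL|$ with the following properties.

\noindent
(i) Its base locus in $P$ is $\{z: r(z)<k\}$.

\noindent
(ii) Let $T\subset D\times D$ be an irreducible curve such that $r\le d$ on
$T\cap P$, where $2d<k$. Then every member of $\La_k$ contains $T$ with
multiplicity at least $k-2d$.
\end{lem}

\begin{proof}
For fixed $x_1,\ldots,x_k$ the left-hand side of (\ref{wedgeeq}), computed for
$F^z$, is a global section of $\bigwedge^{2k}\VV^*$ on $P$ by
(\ref{changeeq}). Exterior product with $\bigwedge^2\QQ^*=\LL^{-1}$ embeds
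$\bigwedge^{2k}\VV^*$ as a subbundle into $\bigwedge^{2k+2}V^*\otimes\LL$.
Taking components we get sections of $\LL$, and they extend to $D\times D$ by
Hartogs' theorem. Let $\La_k$ be the linear system spanned by all these
sections as $x_1,\ldots,x_k$ vary. Then (i) is clear.

Locally our sections are combinations of maximal minors of the matrix of the
$2k$ functionals $e_{x_i},F^z_{x_i}$. In the situation of (ii) this matrix has
rank at most $k+2d$ at every point of $T\cap P$, by Lemma \ref{ranklem}(ii).
Hence, its $2k\times 2k$ minors vanish along $T$ to order at least $k-2d$.
\end{proof}

\subsection{}
Next we study the curves along which $r$ is small.

\begin{prop}\label{lowprop}
Let $Y$ be a curve of genus at most $g^2/53$, and let $p_1\neq p_2$ be
morphisms $Y\to D$, with $p_1$ nonconstant. Suppose that
$2r(z)+2\le g/24$ for all $z\in P$ in the image of $(p_1,p_2)$. Set
$$u=f\circ p_1-f\circ p_2:Y\to J.$$
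Then either $u_*=0$, or $u_*=c\rho_*$ for a constant $c$ and a nonconstant
morphism $\rho:Y\to C$.
\end{prop}

\begin{proof}
{\it Step 1: a family of rational forms on $C$.}
The pull-back of $\VV|_P$ extends to a subbundle $\UU\subset V\otimes\OO_Y$ of
corank $2$. By continuity, $f^*v$ vanishes at $p_1(y)$ and $p_2(y)$ for every
$y\in Y$ and $v\in\UU_y$. Let us cover $Y$ by discs $Y_\alpha$ carrying
holomorphic families $\om^\alpha_y$ of the differentials
$\om_{(p_1(y),p_2(y))}$. The formula in \ref{invsec} defines holomorphic
families of maps $F^{\alpha,y}:\UU_y\to H^0(C,K_C^2)$, $y\in Y_\alpha$.

Let $d$ be the value of $r$ at a general point of $Y$. Choose
$x_1,\ldots,x_d$ satisfying (\ref{wedgeeq}) at that point, and hence at all
but finitely many points. The common kernel of the corresponding $2d$
functionals does not depend on $\alpha$, so it gives a subbundle
$\UU'\subset V\otimes\OO_Y$ of corank $2d+2$. By Lemma \ref{ranklem}(i) the
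expression
$$\la^\alpha(y,x)=\frac{F^{\alpha,y}(v_y)(x)}{v_y(x)}$$
does not depend on the choice of a nowhere zero local section $v_y$ of $\UU'$.
It is a meromorphic section of $pr_C^*K_C$ on $Y_\alpha\times C$. By
(\ref{changeeq}),
\begin{equation}\label{cocycleeq}
\la^\alpha(y,\cdot)-\la^\beta(y,\cdot)=f_*(\om^\alpha_y-\om^\beta_y).
\end{equation}
These differences are holomorphic, so the polar divisors of the $\la^\alpha$
glue into an effective divisor $\Ga$ on $Y\times C$.

The divisor $\Ga$ is locally contained in the zero divisor of every section
$v_y$ as above. Hence, it contains no fiber $\{y\}\times C$, and
$\UU'_y\subset V(-\Ga_y)$. Since $2d+3<\de$, (BN1) shows that
$$\deg\Ga_y\le 2d+2\le g/24.$$
Applying Corollary \ref{graphcor} to the union of those components of $\Ga$
that dominate $C$, we find that either $\Ga=Y\times E$ or
$\Ga=j\Ga_\rho+Y\times E$. Here $E$ is an effective divisor on $C$, $j\ge 1$,
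and $\Ga_\rho$ is the graph of a nonconstant morphism $\rho:Y\to C$.

\medskip\noindent
{\it Step 2: a residue formula.}
We claim that for $\eta\in H^0(Y,K_Y)$ and for general $x\in C$,
\begin{equation}\label{reseq}
(u_*\eta)(x)=-\sum_{y\in Y}\Res_y\bigl(\la^\alpha(\cdot,x)\eta\bigr).
\end{equation}
Indeed, the cocycle $\om^\alpha-\om^\beta$ defines a class in
$H^1(Y,\OO_Y)\otimes H^0(D,K_D)$. Pairing it with $\eta$ we obtain a
holomorphic form on $D$. Its value at a general point $b$ is the sum of the
residues of $\om^\alpha_y(b)\eta$. In a local coordinate on $D$, the function
$y\mapsto\om^\alpha_y(b)$ has the principal part $(b-p_1(y))^{-1}$ at the
points of $p_1^{-1}(b)$, the principal part $-(b-p_2(y))^{-1}$ at the points
of $p_2^{-1}(b)$, and no other poles. So the form in question is
$p_{2*}\eta-p_{1*}\eta$. By (\ref{cocycleeq}), the pairing of $\eta$ with the
cocycle $\la^\alpha-\la^\beta$ is
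$f_*(p_{2*}\eta-p_{1*}\eta)=-u_*\eta$. This gives (\ref{reseq}).

If $\Ga=Y\times E$, then (\ref{reseq}) shows that $u_*=0$. From now on we
assume that $\Ga=j\Ga_\rho+Y\times E$.

\medskip\noindent
{\it Step 3: the pole is simple and its residue is constant.}
The leading coefficients of the $\la^\alpha$ along $\Ga_\rho$ glue into a
nonzero global section $c$ of
$$pr_C^*K_C(\Ga)|_{\Ga_\rho}\simeq\rho^*\bigl(K_C^{1-j}(E)\bigr).$$
Since $\deg E<2g-2$, this forces $j=1$. Thus, $c$ is a rational function on
$Y$, and at a general point of $\Ga_\rho$ the principal part of $\la^\alpha$
is $c(y)\,dx/(x-\rho(y))$. Now (\ref{reseq}) becomes
$$u_*\eta=\rho_*(c\eta).$$
In particular, $\rho_*(c\eta)$ is holomorphic for every $\eta$.

Suppose that $c$ has a pole lying over $x_0\in C$. Let $t$ be a local
coordinate at $x_0$, and let $i\ge 1$ be minimal such that $t^ic$ is regular
along $\rho^{-1}(x_0)$. Then for every $\eta$ we have
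$$\sum_{y\in\rho^{-1}(x_0)}\Res_y(t^{i-1}c\eta)=
\Res_{x_0}\bigl(t^{i-1}\rho_*(c\eta)\bigr)=0.$$
Hence, the principal parts of $t^{i-1}c$ along $\rho^{-1}(x_0)$ are those of a
nonconstant section of $\OO_Y(\rho^*x_0)$. It follows that the gonality of $Y$
is at most $\deg\rho$. But by the Hurwitz formula
$\deg\rho\le g^2/(53(g-1))<\de$, whereas a cover of $C$ has gonality at least
$\de$. Thus, $c$ has no poles, so it is constant.
\end{proof}

\subsection{Proof of Theorem \ref{mainthm}}
Since $f^*$ is injective, we have $g\le h\le g^{3/2}/600$. In particular,
$g\ge 600^2$ and $h<g^2/53$. Let us set
$$k=\lfloor g/144\rfloor\ge g/145.$$

By Corollary \ref{graphcor} there is at most one nonconstant morphism
$\pi:D\to C$. If it exists, let $e$ be its degree. The operator $f_*\pi^*$ on
$V$ comes from an endomorphism of $J$, so it is the multiplication by an
integer $l$. We set $f'=[e]\circ f-[l]\circ\iota\circ\pi$, so that
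$f'_*\pi^*=0$. If $\pi$ does not exist, we set $f'=f$.

It is enough to prove that $f'$ is constant. Indeed, then $\pi$ exists, and
on $H_1(D,\Z)$ the map $f$ induces $l/e$ times the map induced by $\pi$. The
image of the latter has index at most $e<2^{2g}$ in $H_1(C,\Z)$, so it is not
contained in $pH_1(C,\Z)$ for any prime $p$. Hence, $m=l/e$ is an integer and
$f-[m]\circ\iota\circ\pi$ is constant.

Suppose that $f'$ is not constant. Replacing $f$ by $f'$ we can assume that
\begin{equation}\label{ortheq}
f_*\pi^*=0\quad\text{if $\pi$ exists.}
\end{equation}
We apply the constructions of \ref{invsec} to $f$.

\medskip\noindent
{\it Step 1: one has $r(z)\ge 3k$ for some $z\in P$.}
Otherwise $2r+2\le 6k\le g/24$ on $P$. Then we can apply Proposition
\ref{lowprop} with $Y=D$, $p_1=\id$ and $p_2$ constant. Since
$u_*=f_*\neq 0$, we find that $\pi$ exists and $f_*=c\pi_*$ with $c\neq 0$.
This contradicts (\ref{ortheq}).

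Thus, Lemma \ref{syslem} provides both $\La_k$ and $\La_{3k}$. Let $N$ be the
fixed part of $\La_k$. Since $r=0$ on $\De$, we have $N\ge k\De$. The moving
part $\LL-N$ is nef and has degrees at most $2h-2$ on the fibers, and the same
is true for $\LL$. Applying (\ref{hodgeeq}) to both we obtain
\begin{equation}\label{normeq}
\|N\|\le 4h-4.
\end{equation}

\medskip\noindent
{\it Step 2: the components of $N$ have small degree and genus.}
Let $T$ be an irreducible component of $N$. By Lemma \ref{syslem}(i) we have
$r<k$ on $T\cap P$. By Lemma \ref{syslem}(ii) every member of $\La_{3k}$
contains $kT$. Hence, the degrees $n_1,n_2$ of $T$ over the two factors
satisfy
$$n_i\le\frac{2h-2}{k}<\frac{\sqrt g}{2}.$$
Using the adjunction formula and the inequality $T^2\le 2n_1n_2$ we get
$$p_a(T)\le 1+n_1n_2+(n_1+n_2)(h-1)\le 1+\frac g4+\frac{g^2}{600}
<\frac{g^2}{53}.$$

\medskip\noindent
{\it Step 3: the action of the components of $N$.}
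Let $Y$ be the normalization of $T$ and let $p_1,p_2:Y\to D$ be the
projections. Then $T$ acts on $H^0(D,K_D)$ by $T_*=p_{2*}p_1^*$. If $T$ is a
fiber of one of the projections, this operator is zero. We claim that in all
other cases
\begin{equation}\label{eigeneq}
f_*T_*=n_1f_*.
\end{equation}
This is clear for $T=\De$. For $T\neq\De$, Step 2 allows us to apply
Proposition \ref{lowprop} to $u=f\circ p_1-f\circ p_2$.

Suppose that $u_*=c\rho_*$ for a nonconstant $\rho:Y\to C$. The image of
$(p_i,\rho):Y\to D\times C$ has degree at most $n_i\le g/24$ over $D$. By
Corollary \ref{graphcor} it is a graph. Thus, $\pi$ exists and
$\rho=\pi\circ p_1=\pi\circ p_2$. Now (\ref{ortheq}) gives
$$c\deg(\rho)\id_V=u_*\rho^*=(n_1-n_2)f_*\pi^*=0.$$
So in any case $u_*=0$, i.e., $f_*p_{2*}=f_*p_{1*}$. Composing with $p_1^*$ we
get (\ref{eigeneq}).

\medskip\noindent
{\it Step 4: conclusion.}
Since $N\ge k\De$, summing over the components of $N$ we obtain
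$f_*N_*=\nu f_*$ with $\nu\ge k$. The map $f_*$ has rank $g$, so the adjoint
of $N_*$ acts as $\nu$ on a $g$-dimensional subspace. Therefore,
$$\|N\|\ge k\sqrt g\ge\frac{g^{3/2}}{145}>\frac{g^{3/2}}{150}\ge 4h,$$
which contradicts (\ref{normeq}).
\qed

\subsection{}\label{examplesec}

{\it Proof of Corollary \ref{gapcor}.}
The first assertion is Theorem \ref{mainthm} applied to the normalization of
the curve. The curve $[m]\iota(C)$ is dominated by $C$ and generates $J$, so
its geometric genus is $g$.
\qed

\medskip\noindent
{\it Proof of Corollary \ref{factorcor}.}
Homomorphisms from the Jacobian $JD$ to $J$ correspond to morphisms $D\to J$
modulo translations. By Theorem \ref{mainthm}, the group $\Hom(JD,J)$ is zero
if $D$ does not cover $C$, and is infinite cyclic if it does. Since
$\End(J)=\Z$, its rank is the multiplicity of $J$ in $JD$.
\qed

\medskip

Finally, here is the example mentioned in the Introduction. The curve $C$
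admits a simply branched cover $C\to\PP^1$ of degree $\de$. It has
$2g+2\de-2$ branch points and its monodromy is the full symmetric group. Hence,
the pairs of points lying in one fiber form an irreducible essential curve in
$C^{(2)}$. A transposition acts on the set of pairs as a product of $\de-2$
disjoint transpositions. So the geometric genus $h$ of this curve is given by
$$2h-2=(\de-2)(2g+2\de-2)-\de(\de-1),$$
that is, $h=(5/8+o(1))g^2$. Since $C$ is not hyperelliptic, $C^{(2)}$ embeds
into $J$. Thus, for large $g$ the smallest geometric genus greater than $g$ of
a curve on $J$ lies between $g^{3/2}/600$ and $(5/8+o(1))g^2$.

\end{document}
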